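\documentclass[12pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage{enumerate}

\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Symplectic blow-ups are not unique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We construct two symplectic embeddings of the same ball into a closed toric $6$-manifold which are not isotopic. Thus the space of symplectic embeddings of a ball into a closed connected symplectic manifold need not be connected. The two embeddings differ by a twist with the suspended Hopf map, realized as an orbit map. A variation of the construction gives infinitely many components in every dimension $2n\geq 6$. In every dimension $2n\geq 8$ we obtain a simply-connected K\"ahler manifold with infinitely many pairwise non-symplectomorphic one-point blow-ups of the same size.
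\end{abstract}

\section{Introduction}

Ever since Gromov's nonsqueezing theorem \cite{Gromov}, embedded balls have been basic test objects of symplectic topology. They are also the input of the symplectic blow-up, which removes a ball of capacity $c$ and collapses its boundary along the Hopf fibration. Isotopic embeddings give symplectomorphic blow-ups. This leads to two questions about a closed connected symplectic manifold $M$, which go back to the work of McDuff \cite{McD91,McD93}; see also \cite[Section 7.1]{MS1}. Is the space $\Emb(c,M)$ of symplectic embeddings of the ball of capacity $c$ connected? And is the blow-up of $M$ determined, up to symplectomorphism, by the number $c$?

In dimension four there are strong positive results. After work of McDuff \cite{McD91,McD93}, Lalonde \cite{Lalonde} and Biran \cite{Biran}, both questions were answered affirmatively in \cite{McD98} for a class containing all rational and ruled surfaces. The higher homotopy groups of $\Emb(c,M)$ may nevertheless depend on $c$ \cite{LP}. In higher dimensions, Entov--Verbitsky \cite{EV} proved uniqueness results for the restricted class of K\"ahler-type embeddings. Disconnected embedding spaces are known when the target is the noncompact camel space \cite{EG}, and when the ball is replaced by a polydisc or by other domains \cite{FHW,GU}. We are not aware of an earlier example for a ball in a closed manifold.

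In this article we answer both questions in the negative. The first one fails already for toric manifolds.

\begin{thm}\label{thm:toric}
For every $n\geq 3$ there are a closed symplectic toric manifold $M$ of dimension $2n$ and a number $c>0$ such that $\Emb(c,M)$ is disconnected.
\end{thm}

For $n=3$ the manifold is obtained from $\CC P^3$ by two blow-ups along rational curves. If one allows an elliptic curve as a centre, even finiteness is lost.

\begin{thm}\label{thm:infinite}
For every $n\geq 3$ there are a smooth rational projective variety $M$ of real dimension $2n$, a K\"ahler form on $M$, and $c>0$ such that $\Emb(c,M)$ has infinitely many components.
\end{thm}

In dimension six our embeddings are permuted by symplectomorphisms, so that their blow-ups agree. In higher dimensions this symmetry can be destroyed.

\begin{thm}\label{thm:blowup}
For every $n\geq 4$ there are a smooth rational projective variety $M$ of real dimension $2n$, a K\"ahler form on $M$, and $c>0$ such that the blow-ups of $M$ along the elements of $\Emb(c,M)$ fall into infinitely many symplectomorphism classes.
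\end{thm}

These blow-ups are deformation equivalent and their symplectic forms are cohomologous. In particular they have the same Gromov--Witten invariants.

The construction is modelled on that of Goertsches--Konstantis--Zoller \cite{GKZ}. They represent suspensions of the Hopf map by orbit maps, compose with the collapsing map of a projective space, and use the result to twist a $\CC P^1$-bundle in a way that cohomology does not detect. Thurston's argument \cite{Thurston} then provides symplectic forms. We use one of their maps, $S^4\to S^4/S^1=\SU(2)$, to twist a ball instead of a manifold. Being an orbit map, it extends to an invariant map $g$ on an $\SU(2)$-manifold, so that $x\mapsto g(x)\cdot x$ is a diffeomorphism. Thurston's argument makes it symplectic, and the Hopf class reappears in the family of holomorphic spheres through the centre of a large ball.

Detecting fibrewise rotations by the bordism class of a compact moduli space is an idea of McDuff \cite{McD87}. She used it to find cohomologous, deformation equivalent forms which are not isotopic and, after blowing up a submanifold, not symplectomorphic. Related obstructions are due to Seidel \cite{Seidel} and, for simply-connected monotone manifolds, to Smith--Ward \cite{SW}. In our setting it is the ball itself that makes the moduli space compact.

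The table shows which statements hold for all manifolds of the given type and all $c$. The first row is \cite{McD98}, and the negative entries are the theorems above.

\begin{center}
\begin{tabular}{c|ccc}
type & $\Emb(c,M)$ connected & $\pi_0\Emb(c,M)$ finite & blow-up unique\\ \hline
rational, $\dim=4$ & yes & yes & yes\\
toric, $\dim\geq 6$ & no & ? & ?\\
rational, $\dim=6$ & no & no & ?\\
rational, $\dim\geq 8$ & no & no & no
\end{tabular}
\end{center}

\section{Symplectic balls}\label{sec:balls}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\geq 6$, and let $B^{2n}(c)=\{z\in\CC^n\mid \pi|z|^2\leq c\}$. We equip $\Emb(c,M)$ with the $C^\infty$-topology. By the isotopy extension theorem, $\iota_0$ and $\iota_1$ lie in the same component if and only if $\iota_1=\psi\circ\iota_0$ for a Hamiltonian diffeomorphism $\psi$. All embeddings we use come with an extension to a slightly larger ball. Fubini--Study forms are normalized so that lines have area $1$.

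We write $M_\iota$ for the blow-up along $\iota$ and $e$ for the negative of the class dual to the exceptional divisor. Then $H^2(M_\iota;\ZZ)=H^2(M;\ZZ)\oplus\ZZ e$, the symplectic class is $[\omega]+ce$, and $\int e^n=-1$. There is a smooth blow-down map $M_\iota\to M$ which sends the exceptional divisor to $p=\iota(0)$.

\begin{defn}\label{def:plane}
A \emph{plane of class $A\in H_2(M;\ZZ)$ through $\iota$} is a submanifold $V\subset M$, symplectomorphic to $\CC P^2$, whose lines represent $A$, and which belongs to a chain $V=M_2\subset M_3\subset\dots\subset M_n=M$ of closed symplectic submanifolds with $\dim M_j=2j$ such that
\begin{enumerate}
\item near $B^{2n}(c)$, the set $\iota^{-1}(M_j)$ agrees with $\CC^j\subset\CC^n$;
\item for $j<n$, the class dual to $M_j$ in $M_{j+1}$ is the restriction of a class $y_j\in H^2(M)$ with $y_j(A)=0$.
\end{enumerate}
\end{defn}

In this situation $\omega(A)=1$ and $c_1(A)=3$. If $\varphi$ is a symplectomorphism, then $\varphi(V)$ is a plane through $\varphi\circ\iota$.

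\begin{ex}\label{ex:product}
Let $V$ be a plane through $\iota\colon B^6(c)\to W$, where $\dim W=6$ and $c<1$. Let $Q=(\CC P^1)^{n-3}$, with factors of area $2$. Using the inclusion $B^{2n}(c)\subset B^6(c)\times B^2(c)^{n-3}$ and the round discs around $0\in\CC P^1$, we obtain an embedding $\iota'\in\Emb(c,W\times Q)$. The submanifolds $W\times(\CC P^1)^i\times\{0\}$ show that $V\times\{0\}$ is a plane through $\iota'$.
\end{ex}

We will always choose the capacity as follows:
\begin{equation}\label{eq:star}
\omega(H_2(M;\ZZ))\subset\delta\ZZ\quad\text{and}\quad c=1-\delta,\qquad\text{where $\delta^{-1}\geq 2$ is an integer.}\tag{$*$}
\end{equation}
Besides Gromov compactness, and transversality and orientability for moduli spaces of simple spheres \cite[Chapters 3 and 5]{MS2}, we need the following facts. All almost complex structures in this section are compatible with the symplectic form.
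\begin{enumerate}[(a)]
\item A $J$-sphere which is not contained in a closed $J$-complex submanifold of real codimension two has nonnegative intersection number with it. The number is zero only if they are disjoint \cite[Proposition 7.1]{CM}.
\item A real linear Cauchy--Riemann operator on a line bundle of degree $d\geq-1$ over $S^2$ is surjective. If $d\geq0$, so is its restriction to the sections vanishing at a given point \cite[Appendix C]{MS2}.
\item For every $J$ on $\CC P^2$, the $J$-spheres of degree one through a point are embedded and form a smooth fibration of its complement. For every $J$ on a one-point blow-up of $\CC P^2$ in which the fibre class has the smallest positive area, the $J$-spheres in this class form a smooth $S^2$-bundle over $S^2$. See \cite{Gromov,McD90} and \cite[Section 9.4]{MS2}.
\end{enumerate}

\begin{prop}\label{prop:pencil}
Assume \eqref{eq:star}, and let $V_0,V_1$ be planes of class $A$ through the same embedding $\iota$. Then there are a compact oriented $3$-manifold $P$ bounded by two spheres $P_0$ and $P_1$, an oriented $S^2$-bundle $\cC\to P$ with a section $\Sigma$, and a smooth map $\ev\colon\cC\to M$ with the following properties. The fibres represent $A$, we have $\ev(\Sigma)=\{p\}$, and $\ev$ maps $\cC|_{P_i}\setminus\Sigma$ diffeomorphically onto $V_i\setminus\{p\}$.
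\end{prop}

\begin{proof}
Consider the contractible space of those $J$ which are standard on $\iota(B^{2n}(c))$. For such $J$ let $\mathcal M(J)$ be the space of $J$-spheres $u$ of class $A$ with $u(\infty)=p$, modulo the affine group of $\CC$. Its expected dimension is $2c_1(A)-4=2$.

By the monotonicity inequality, a nonconstant $J$-sphere through $p$ has area at least $c$ inside the ball. It also has to leave the ball, on which $\omega$ is exact. So its area exceeds $c$, and by \eqref{eq:star} it is at least $1=\omega(A)$. Consequently a stable map of class $A$ through $p$ has only one nonconstant component, and this component is simple. Thus the union of the $\mathcal M(J_t)$ is compact for every path $J_t$.

Choose $J_i$, for $i=0,1$, such that all members of the chain of $V_i$ are complex. This can be done inductively along the chain, by the first condition in Definition \ref{def:plane}. By (a) and the second condition, an element of $\mathcal M(J_i)$ which lies in $M_{j+1}$ lies in $M_j$, since it passes through $p\in M_j$. Hence $\mathcal M(J_i)$ is the family of lines through $p$ in $V_i$ described in (c). The linearized operator of such a line preserves a filtration of $u^*TM$ whose quotients have degrees $2,1,0,\dots,0$. By (b), the space $\mathcal M(J_i)$ is regular.

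Transversality for a path from $J_0$ to $J_1$ can be achieved by perturbations outside the ball. Indeed, every sphere in question has injective points mapped outside the ball. An element of the cokernel of the universal linearized operator, taken on sections vanishing at $\infty$, vanishes near these points. It solves the adjoint equation on $S^2\setminus\{\infty\}$, so it is zero by unique continuation. For a generic path we let $P$ be the parametrized moduli space, $\cC$ its universal curve, and $\Sigma$ the section given by the point $\infty$.
\end{proof}

There is an analogue in the blow-up which does not refer to the exceptional divisor. The proper transform $\widetilde V\subset M_\iota$ of a plane is a one-point blow-up of $\CC P^2$. Its fibre class $B$ is the difference of $A$ and the class of a line in the exceptional divisor, so that $e(B)=-1$.

\begin{prop}\label{prop:ruling}
Assume \eqref{eq:star}. Let $V_0$ and $V_1$ be planes of class $A$ through $\iota_0$ and $\iota_1$, and let $\Psi\colon M_{\iota_0}\to M_{\iota_1}$ be a symplectomorphism with $\Psi_*B=B$. Then there are an oriented $S^2$-bundle $\cC$ over a compact oriented $3$-manifold and a smooth map $\ev\colon\cC\to M_{\iota_1}$ such that the fibres represent $B$, and $\partial\cC$ has two components, which are mapped diffeomorphically onto $\Psi(\widetilde V_0)$ and $\widetilde V_1$.
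\end{prop}

\begin{proof}
The class $B$ has area $\delta$, which is the smallest positive area in $M_{\iota_i}$. So for all $J$ the spheres of class $B$ are simple and there is no bubbling. Since $c_1(B)=4-n$, the unparametrized moduli space has expected dimension $2$. Choose $J_i$ on $M_{\iota_i}$ such that the proper transforms $\widetilde M_j$ of the chain of $V_i$ are complex. The class dual to $\widetilde M_j$ in $\widetilde M_{j+1}$ is the restriction of $y_j+e$, which has value $-1$ on $B$. By (a), all $J_i$-spheres of class $B$ lie in $\widetilde V_i$, and by (c) they fibre it. They are regular by (b), the degrees now being $2,0,-1,\dots,-1$. Take the universal curve over a generic path from $\Psi_*J_0$ to $J_1$.
\end{proof}

In both propositions the two ends of $\cC$, with their symplectic orientations, occur in $\partial\cC$ with opposite signs, because the square of the symplectic form integrates to zero over $\partial\cC$.

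\section{The toric example}\label{sec:toric}

We construct a toric threefold $W$ with a plane $V$ and a diffeomorphism which changes the homotopy class of the inclusion of $V$ by a torsion class. Afterwards we make this diffeomorphism symplectic.

\subsection{The construction}

Let
\[
X=\{([z_0:z_1:z_2:z_3],[w_0:w_1])\in\CC P^3\times\CC P^1\mid z_0w_1=z_1w_0\}
\]
be the blow-up of $\CC P^3$ along the line $\Delta=\{z_0=z_1=0\}$. Its exceptional divisor is $Z=\Delta\times\CC P^1$. The projection $X\to\CC P^1$ has fibres $\CC P^2$, among them $V=\{w_1=0\}$ and $V'=\{w_0=0\}$. We define $W$ as the blow-up of $X$ along the curve $S=Z\cap V'$. As $V$ is disjoint from $S$, we may regard it as a submanifold of $W$. Let $A$ be the class of its lines.

The group $\SU(2)$ acts on $\CC P^3$ and on $X$ through the vectors $(z_0,z_1)$ and $(w_0,w_1)$. The orbit map of both actions is the map to the unit disc $D^3\subset\CC\oplus\RR$ given by
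\[
m(z)=|z|^{-2}\,(2z_2\overline{z_3},\,|z_2|^2-|z_3|^2).
\]
The preimage of $\partial D^3$ in $X$ is $Z$. Choose a smooth map $\chi\colon D^3\to\SU(2)$ which equals $1$ near $\partial D^3$, and for which $-1$ is a regular value with a single preimage, different from the origin. Thus $\chi$ has degree $\pm1$. We put
\[
g=\chi\circ m,\qquad h\colon X\to X,\quad h(x)=g(x)\cdot x.
\]
Since $g$ is invariant, $h$ is a diffeomorphism with inverse $x\mapsto g(x)^{-1}\cdot x$. It is the identity near $Z$, so it lifts to a diffeomorphism $\tilde h$ of $W$. The lift fixes the line $V\cap Z$ and hence the class $A$.

The restriction of $g$ to $V$ factors as
\begin{equation}\label{eq:hopf}
V=\CC P^2\longrightarrow\CC P^2/\CC P^1=S^4\longrightarrow S^4/S^1=D^3/\partial D^3\longrightarrow\SU(2).
\end{equation}
By the formula for $m$, the middle map is the suspension of the Hopf map. This is one of the orbit maps used in \cite[Section 3.1]{GKZ}.

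To detect it, let $\widetilde Z$ and $E$ be the proper transforms of $Z$ and $V'$ in $W$. Let $L$ and $L'$ be the line bundles of the divisors $\widetilde Z+V$ and $E$, with canonical sections $s$ and $s'$. These divisors are disjoint, so $(s,s')$ vanishes nowhere. The degrees of $L$ and $L'$ on $A$ are $1$ and $0$.

Now let $f\colon\CC P^2\to W$ be a map which sends the class of a line to $A$. Then $f^*L'$ has a trivialization, unique up to homotopy, and $f^*(s,s')$ becomes a nowhere vanishing section of $f^*L\oplus\CC$. After a small perturbation, the locus where it lies on the ray $\{0\}\times\RR_{<0}$ is a closed $1$-manifold $Y_f$ with normal bundle $f^*L\oplus\RR$. The virtual bundle $T\CC P^2-f^*L$ has a unique spin structure, which therefore induces one on $Y_f$. The class
\[
\kappa(f)=[Y_f]\in\Omega_1^{\mathrm{Spin}}=\ZZ_2
\]
depends only on the homotopy class of $f$, by the same construction on $\CC P^2\times[0,1]$. This is a twisted form of the Pontryagin construction for maps from $4$-manifolds to $S^3$, compare \cite{KMT}. Nowhere vanishing sections of sums of two line bundles are also used in \cite{FGIL}, to distinguish toric manifolds.

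\begin{lem}\label{lem:kappa}
The inclusion of $V$ has $\kappa=0$, whereas $\kappa(\tilde h|_V)=1$.
\end{lem}

\begin{proof}
On $V$ the section $s'$ trivializes $L'$, and for this trivialization the locus is empty.

The image $h(V)$ lies in $X\setminus S$. There, $(L,s)$ and $(L',s')$ are the pullbacks of $(\cO_{\CC P^3}(1),z_1)$ and $(\cO_{\CC P^1}(1),w_0)$. If $(\alpha,\beta)$ denotes the first column of $g|_V$, then
\[
h([z_0:0:z_2:z_3],[1:0])=([\alpha z_0:\beta z_0:z_2:z_3],[\alpha:\beta]).
\]
So the pulled back section is the section $(\beta z_0,\alpha)$ of $\cO(1)\oplus\CC$. Since $\alpha=1$ where $z_0=0$, it lies on the ray exactly along $(g|_V)^{-1}(-1)$. This is a circle in the chart $\CC^2=\{z_0\neq0\}$. Over this contractible chart, $z_0$ trivializes $\cO(1)$ and the spin structure is the standard one. Hence the spin structure of the circle comes from its Pontryagin framing for the map $S^4\to\SU(2)$ in \eqref{eq:hopf}. This map generates $\pi_4(S^3)\cong\Omega_1^{\mathrm{fr}}\cong\Omega_1^{\mathrm{Spin}}$.
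\end{proof}

By pulling back $L$, $L'$ and their sections we define $\kappa$ also for maps to $W\times Q$, with $Q$ as in Example \ref{ex:product}.

\begin{prop}\label{prop:kappa}
Equip $M=W\times Q$ with a symplectic form and assume \eqref{eq:star}. Then any two planes $V_0,V_1$ of class $A$ through the same embedding have the same invariant $\kappa$.
\end{prop}

\begin{proof}
Take $\cC\to P$ from Proposition \ref{prop:pencil}. The complement of $\Sigma$ is the total space of a complex line bundle $N\to P$, and $\ev$ descends to the Thom space $T=\cC/\Sigma$. By the Thom isomorphism, a line bundle on $T$ is determined by its degrees on the fibres. Thus $\ev^*L'$ is trivial and $c_1(\ev^*L)$ is the Thom class. In particular, the restriction of $\ev^*L$ to the total space of $N$ is isomorphic to the pullback of $N$. It follows that $TN-\ev^*L$ is the pullback of $TP$. It has a spin structure, because $P$ is an orientable $3$-manifold.

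Trivialize $\ev^*L'$ such that the value of $\ev^*(s,s')$ at the base point of $T$ is not on the ray. After a small perturbation, the preimage of the ray is a compact surface in $N$ with normal bundle $\ev^*L\oplus\RR$, and hence a spin surface. The two boundary components $V_i\setminus\{p\}$ of $N$ are simply-connected, so on them our spin structure is the one used to define $\kappa$. The surface is therefore a spin bordism between the two $1$-manifolds.
\end{proof}

\subsection{Symplectic structures}\label{sec:symplectic}

We use Thurston's argument \cite{Thurston} in the following form, which is immediate from compactness of the unit sphere bundle. Let $\eta_t,\theta_t$, $t\in[0,1]$, be paths of $2$-forms along a compact subset of an almost complex manifold. Suppose that $\eta_t(v,Jv)\geq0$ for all $v$, and that $\theta_t(v,Jv)>0$ whenever $v\neq0$ and $\eta_t(v,Jv)=0$. Then for small $\varepsilon>0$ all the forms $\eta_t+\varepsilon\theta_t$ tame $J$ along that subset.

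For the moment let $(X,J,\omega)$ be any compact K\"ahler manifold, and let $\pi\colon W\to X$ be the blow-up along a complex submanifold $S$, with exceptional divisor $D$. For every neighbourhood $U$ of $S$ there is a closed real $(1,1)$-form $\theta$ which is supported in $\pi^{-1}(U)$, is dual to $-D$, and is positive on the fibres of $D\to S$. For small $\varepsilon>0$ the form
\[
\omega_\varepsilon=\pi^*\omega+\varepsilon\theta
\]
is K\"ahler \cite[Section 3.3.3]{Voisin}.

\begin{lem}\label{lem:moser}
Let $h$ be a diffeomorphism of $X$ preserving $S$, covered by a diffeomorphism $\tilde h$ of $W$ which is holomorphic on the fibres of $D\to S$. Suppose that $\omega$ is joined to $h^*\omega$ by a path of cohomologous symplectic forms $\eta_t$ which tame $J$ at the points of $S$. If first $U$ and then $\varepsilon$ are chosen sufficiently small, then $\tilde h$ is isotopic to a symplectomorphism of $(W,\omega_\varepsilon)$.
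\end{lem}

\begin{proof}
All $\eta_t$ tame $J$ on a compact neighbourhood $K$ of $S$. Choose $U$ with $U\cup h^{-1}(U)\subset K$. The forms $\theta_t=(1-t)\theta+t\tilde h^*\theta$ are cohomologous, supported over $K$, and positive on $\ker d\pi$. For small $\varepsilon$, the forms $\pi^*\eta_t+\varepsilon\theta_t$ thus tame the complex structure of $W$ over $K$. Elsewhere they agree with $\eta_t$. So they form a path of cohomologous symplectic forms from $\omega_\varepsilon$ to $\tilde h^*\omega_\varepsilon$, and Moser's theorem applies.
\end{proof}

We return to our example and equip $X\subset\CC P^3\times\CC P^1$ with $\omega=\omega_{\CC P^3}+a\,\omega_{\CC P^1}$.

\begin{prop}\label{prop:toricsymp}
For small $a>0$, the diffeomorphism $h$ satisfies the assumptions of Lemma \ref{lem:moser}.
\end{prop}

\begin{proof}
Fix $v\in\partial D^3$. The maps $g_t=\chi((1-t)v+tm)$ are invariant, so $h_t(x)=g_t(x)\cdot x$ is an isotopy from the identity to $h$. The same formula defines an isotopy of $\CC P^3$. A point $z\in\Delta$ is fixed by $\SU(2)$, so the derivative of $h_t$ at $z$ is that of the unitary transformation $g_t(z)$. Therefore, at the points of $Z$,
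\[
h_t^*\omega=\omega_{\CC P^3}+a\,h_t^*\omega_{\CC P^1}.
\]
The first summand is nonnegative on complex lines and vanishes only on those tangent to the fibres of $Z\to\Delta$. On each such fibre $h_t$ is a rotation, so the second summand is positive there. Hence for small $a$ all the forms $h_t^*\omega$ tame $J$ along $Z\supset S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:toric}]
Fix a small rational $a$. Let $T^3$ act on $X$, the first circle rotating $z_1$ and $w_1$, and the other two rotating $z_2$ and $z_3$. Then $X$ is toric with momentum polytope
\[
x_1,x_2,x_3\geq0,\qquad x_2+x_3\leq1,\qquad x_1+x_2+x_3\leq1+a.
\]
The divisor $V$ corresponds to $x_1=0$, and $Z$ and $V'$ correspond to the last two facets. In Delzant's model \cite{Delzant}, the preimage of $\{x_1+x_2+x_3<1\}$ is an open ball of capacity $1$, which meets $V$ in a coordinate plane. Its closure is disjoint from $S$.

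Choose $U$ invariant and disjoint from this ball, average $\theta$ over $T^3$, and take $\varepsilon$ rational. Then $(W,\omega_\varepsilon)$ is toric. If $U$ and $\varepsilon$ are small, it has a symplectomorphism $\varphi$ isotopic to $\tilde h$. As the symplectic class is rational, we can choose $\delta$ and $c$ as in \eqref{eq:star}. Restricting the open ball we obtain $\iota\in\Emb(c,W)$, and $V$ is a plane through $\iota$.

Suppose that $\psi\circ\iota=\varphi\circ\iota$ for a Hamiltonian diffeomorphism $\psi$. Then $\psi(V)$ and $\varphi(V)$ are planes of class $A$ through the same embedding. By Lemma \ref{lem:kappa} and homotopy invariance, their invariants $\kappa$ are $0$ and $1$. This contradicts Proposition \ref{prop:kappa}. For $n>3$ the same argument applies to the toric manifold $W\times Q$, the embedding $\iota'$ of Example \ref{ex:product}, and $\varphi\times\mathrm{id}$.
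\end{proof}

\section{Sharpness of the toric example}

\noindent{\bf Dimension.} A closed symplectic toric $4$-manifold is a rational surface, so its spaces of embedded balls are connected by \cite{McD98}. For the $2$-sphere the same follows from Moser's theorem. Thus the bound $n\geq3$ in Theorem \ref{thm:toric} is optimal, and so is the one in Theorem \ref{thm:infinite}.

\medskip
\noindent{\bf Capacity.} An isotopy of balls restricts to an isotopy of smaller balls. Hence our two embeddings remain non-isotopic for all capacities in $[1-\delta,1)$. Some lower bound is needed, because any two embeddings into a connected manifold become isotopic after restriction to a sufficiently small ball. The latter is also the reason why all one-point blow-ups of a given manifold are deformation equivalent.

\section{The elliptic example}

We now twist along an elliptic curve. The torsion invariant $\kappa$ is then replaced by an integer, which can be made intrinsic to the blow-up.

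\subsection{The construction}

In this section $X=\CC P^2\times\CC P^1$ and $\omega=\omega_{\CC P^2}+2\omega_{\CC P^1}$. Let $C\subset\CC P^2$ be a smooth cubic, and put
\[
V=\CC P^2\times\{[1:0]\},\qquad S=C\times\{[0:1]\}.
\]
Let $\pi\colon W\to X$ be the blow-up along $S$, and let $E\cong\CC P^2$ be the proper transform of $\CC P^2\times\{[0:1]\}$.

Identify $C$ smoothly with $S^1\times S^1$, and let $q\colon C\to S^1\subset\CC$ be one of the projections. Extend $q$ to a tubular neighbourhood so that it is constant along normal geodesics. Let $b\colon\CC P^2\to[0,1]$ be a cutoff function which equals $1$ near $C$ and is supported in this neighbourhood. We take it to be a function of the distance to $C$, with negative derivative where $0<b<1$. Choose a smooth map $F\colon[0,1]\times S^1\to\SU(2)$ with $F(0,u)=1$ and $F(1,u)=\mathrm{diag}(u,\bar u)$, and define
\[
h_t(z,w)=\bigl(z,\;F(tb(z),q(z))\cdot w\bigr),\qquad h=h_1.
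\]
Near $S$, the map $h$ multiplies the coordinate $w_0/w_1$ by $q(z)^2$. So it is covered by a diffeomorphism $\tilde h$ of $W$ which is holomorphic on the exceptional fibres. As $h_0=\mathrm{id}$, the map $\tilde h$ acts trivially on $H^2(W)$, and hence on $H_2(W)$ and $H_4(W)$.

\begin{lem}
The diffeomorphism $h$ satisfies the assumptions of Lemma \ref{lem:moser}.
\end{lem}

\begin{proof}
Let $\alpha$ be the pullback of the angle form under $q$. At a point of $S$, the derivative of $h_t$ is, up to a rotation of $\CC P^1$, of the form $(v,w)\mapsto(v,w+\alpha(v)w_t)$ for some tangent vector $w_t$ of $\CC P^1$. Thus along $S$ we have
\[
h_t^*\omega=\omega+\alpha\wedge\zeta_t,\qquad\zeta_t=2\omega_{\CC P^1}(w_t,\cdot\,).
\]
For $t=0,1$ we have $\zeta_t=0$, as then all $F(t,u)$ fix $[0:1]$. Let $v_0$ be the vector field on $C$ with $\omega(\,\cdot,v_0)=\alpha$. Then $\alpha(v_0)=0$, and the shear $(v,w)\mapsto(v-\zeta_t(w)v_0,w)$ pulls $h_t^*\omega$ back to $\omega$. This shear is the derivative along $S$ of the time-one map $k_t$ of a vector field which vanishes on $S$. We can choose these fields smoothly in $t$, and zero for $t=0,1$. The forms $k_t^*h_t^*\omega$ then join $\omega$ to $h^*\omega$ and agree with $\omega$ at the points of $S$.
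\end{proof}

Choose $U$ disjoint from the product of $\CC P^2$ with the hemisphere around $[1:0]$, and take $\varepsilon$ rational, both as small as Lemma \ref{lem:moser} requires. We obtain a symplectomorphism $\varphi$ of $(W,\omega_\varepsilon)$ isotopic to $\tilde h$. For every $c<1$, the inclusion $B^6(c)\subset B^4(c)\times B^2(c)$ gives an embedding $\iota\in\Emb(c,W)$ through which $V$ is a plane. So for $k\geq0$ we have planes
\[
V_k=\varphi^k(V)\qquad\text{through}\qquad\iota_k=\varphi^k\circ\iota,
\]
all of the same class $A$.

We distinguish them by a Hopf invariant. Let $\xi$ and $\gamma$ be closed forms of degrees $2$ and $3$ on a manifold, and let $\sigma$ be a form with $d\sigma=\xi\wedge\gamma$. Let $f$ be a smooth map to this manifold from a closed, oriented, simply-connected $4$-manifold $Y$, such that $f^*\xi=d\lambda$ is exact. The form $f^*\sigma-\lambda\wedge f^*\gamma$ is closed, and
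\[
\Lambda(f)=\int_Y f^*\sigma-\lambda\wedge f^*\gamma
\]
does not depend on $\lambda$. It is unchanged under precomposition with maps of degree one. By Stokes' theorem, it agrees on the two ends of any oriented bordism on which $\xi$ becomes exact. In particular it is a homotopy invariant. For a submanifold $Y$ we simply write $\Lambda(Y)$.

We apply this to $W$. Let $\xi$ be a Thom form of $E$, supported in a small tubular neighbourhood. The group $H^3(W;\ZZ)\cong H_1(C;\ZZ)$ consists of the classes dual to the $3$-cycles $\pi^{-1}(\ell)$, where $\ell$ is a closed oriented $1$-manifold in $S\cong C$. Let $\gamma$ be a Thom form of $\pi^{-1}(\ell)$ with small support. Since $H^3(E)=0$, we have $\gamma=d\beta$ on the neighbourhood of $E$, and we put $\sigma=\xi\wedge\beta$.

\begin{lem}\label{lem:lambda}
We have $\Lambda(V_k)=\pm k\deg(q|_\ell)$.
\end{lem}

\begin{proof}
The inclusion of $V_k$ is homotopic to the map $f(z)=(z,G(b(z),q(z)))$, where $G(t,u)=F(t,u)^k\cdot[1:0]$. The map $G\colon[0,1]\times S^1\to\CC P^1$ sends the boundary to $[1:0]$. By the homotopy sequence of the Hopf fibration its degree is $\pm k$. After a homotopy relative to the boundary we may assume that $[0:1]$ is a regular value.

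The image of $f$ avoids the support of $\gamma$. Therefore $f^*\beta$ is closed where it is defined, and
\[
\Lambda(f)=\int f^*(\xi\wedge\beta)=\int_{f^{-1}(E)}f^*\beta.
\]
The surface $f^{-1}(E)$ consists of one torus $\{b=t,\ q=u\}$ for each $(t,u)\in G^{-1}([0:1])$, oriented according to the local degree of $G$. Under the identification $E=\CC P^2$, the map $f$ is the identity on these tori. Each of them bounds the solid torus $\{b\geq t,\ q=u\}$, which has intersection number $\deg(q|_\ell)$ with $\ell$, up to a universal sign. Since $d\beta|_E=\gamma|_E$ is a Thom form of $\ell\subset E$, the claim follows from Stokes' theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
Choose $c$ as in \eqref{eq:star}, and suppose that $\psi\circ\iota_k=\iota_l$ with $\psi$ Hamiltonian. Apply Proposition \ref{prop:pencil} to the planes $\psi(V_k)$ and $V_l$. The class of $\ev^*\xi$ vanishes on the fibres of $\cC$, so it is pulled back from $P$. It also vanishes on the section $\Sigma$, so it is zero. Hence $\Lambda(V_k)=\Lambda(\psi(V_k))=\Lambda(V_l)$, and Lemma \ref{lem:lambda} gives $k=l$. For $n>3$ use $W\times Q$ as before.
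\end{proof}

\subsection{Blow-ups}

The number $\Lambda$ depends on the choice of $\sigma$, which is why $\varphi$ is able to change it. We remove this freedom by blowing up one copy of $V$, which then serves as a point of reference.

Let $n\geq4$, and let $M$ be the blow-up of $W\times Q$ along
\[
R=V\times\{(\infty,\dots,\infty)\}.
\]
We give it a rational K\"ahler form as in Section \ref{sec:symplectic}, which differs from the product form only over a small neighbourhood of $R$. Choose $c$ as in \eqref{eq:star} for $M$. The embeddings $\iota_k'$ and the proper members of the chains from Example \ref{ex:product} avoid this neighbourhood. So $V_k=V_k\times\{0\}$ is a plane through $\iota_k'\in\Emb(c,M)$. We denote the blow-up of $M$ along $\iota'_k$ by $M(k)$. Then $H^3(M(k);\ZZ)=H^3(W;\ZZ)$.

Besides $e$, we consider two classes in $H^2(M(k))$. Let $\rho$ be the negative of the class dual to the exceptional divisor over $R$, and let $\xi$ be the pullback of the class dual to $E\subset W$. The classes $\xi$ and $\gamma\in H^3(M(k))$ come from $W$ and vanish on $V$. Hence in cohomology
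\begin{equation}\label{eq:relations}
\xi\gamma=0,\qquad e\xi=\rho\xi=0,\qquad e\gamma=\rho\gamma=0.
\end{equation}
The class $-e^{n-2}$ is dual to a linear $\CC P^2$ in the exceptional divisor over the point. Since $R$ has trivial normal bundle, $-\rho^{n-2}$ is dual to a parallel copy of $R$, and this copy is homologous to $V_k$ in $M$. It follows that
\begin{equation}\label{eq:dual}
\widetilde V_k\ \text{ is dual to }\ e^{n-2}-\rho^{n-2}.
\end{equation}

Represent these classes by arbitrary closed forms, denoted by the same letters. Choose $\sigma$ with $d\sigma=\xi\wedge\gamma$. For $y\in\{e,\rho\}$ choose $\tau_y$ with $d\tau_y=y\wedge\xi$, and let
\[
\mu_y=[\,y\wedge\sigma-\tau_y\wedge\gamma\,]\in H^6(M(k);\RR)
\]
be the resulting representative of the Massey product $\langle y,\xi,\gamma\rangle$. Let $Y\subset M(k)$ be a closed, oriented, simply-connected $4$-manifold which is dual to $e^{n-2}-\rho^{n-2}$ and on which $\xi$ is exact. We put
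\[
I(Y,\gamma)=\Lambda(Y)-\int_{M(k)}\bigl(e^{n-3}\mu_e-\rho^{n-3}\mu_\rho\bigr).
\]

\begin{lem}\label{lem:I}
The number $I(Y,\gamma)$ depends only on $Y$ and on the cohomology classes of $e$, $\rho$, $\xi$ and $\gamma$. As $\gamma$ runs through $H^3(M(k);\ZZ)$, the values of $I(\widetilde V_k,\gamma)$ form the set $k\ZZ$.
\end{lem}

\begin{proof}
Adding a closed form to $\sigma$ has no effect, by the assumption on the class of $Y$. Adding a closed form to $\tau_y$ has no effect, because $y\gamma=0$ in cohomology and $n-3\geq1$. A change of the representing forms can be accompanied by the following changes of the primitives:
\[
\begin{array}{llll}
\xi\mapsto\xi+d\nu: & \sigma\mapsto\sigma+\nu\wedge\gamma, & \tau_y\mapsto\tau_y+y\wedge\nu, & \lambda\mapsto\lambda+\nu;\\
\gamma\mapsto\gamma+d\nu: & \sigma\mapsto\sigma+\xi\wedge\nu; &&\\
y\mapsto y+d\nu: & \tau_y\mapsto\tau_y+\nu\wedge\xi. &&
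\end{array}
\]
In the first case the forms $\sigma-\lambda\wedge\gamma$ and $y\wedge\sigma-\tau_y\wedge\gamma$ stay the same. In the second they change by $d(\lambda\wedge\nu)$ and $d(\tau_y\wedge\nu)$. In the third only the latter changes, by $d(\nu\wedge\sigma)$. This proves the first claim.

For the second, pull back the forms $\xi,\gamma,\sigma$ of Lemma \ref{lem:lambda} along $M(k)\to W$. This map sends $\widetilde V_k$ onto $V_k$ with degree one, so $\Lambda(\widetilde V_k)=\pm k\deg(q|_\ell)$. As $V\cap E=\emptyset$, we can choose the support of $\rho$ disjoint from those of $\xi$ and $\sigma$. With $\tau_\rho=0$ we get $\mu_\rho=0$. Choose $e$ supported in the preimage of a small ball in $W$. On this ball $\xi=d\lambda_0$, and we take $\tau_e=e\wedge\lambda_0$. Then $\mu_e$ is represented by $e\wedge(\sigma-\lambda_0\wedge\gamma)$. The second factor is pulled back from a closed, hence exact, form on the ball. Thus $\mu_e=0$ as well, and $I(\widetilde V_k,\gamma)=\pm k\deg(q|_\ell)$.
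\end{proof}

The groups $H^2(M(k);\ZZ)$ are all identified with the lattice $H=H^2(M;\ZZ)\oplus\ZZ e$.

\begin{prop}\label{prop:marked}
If a symplectomorphism $\Psi\colon M(k)\to M(l)$ induces the identity on $H$, then $k=l$.
\end{prop}

\begin{proof}
The second homology is torsion-free, so $\Psi_*B=B$. Let $\cC$ be the bordism from Proposition \ref{prop:ruling}. Since $e(B)=-1$, its real cohomology is free over that of the base, with basis $1$ and $\ev^*e$. Since $\xi(B)=0$, the class $\ev^*\xi$ comes from the base. The relation $e\xi=0$ in \eqref{eq:relations} now forces $\ev^*\xi=0$. Hence $\Lambda$ takes the same value on $\Psi(\widetilde V_k)$ and on $\widetilde V_l$. Using \eqref{eq:dual} and the first part of Lemma \ref{lem:I}, we obtain
\[
I(\widetilde V_l,\gamma)=I(\Psi(\widetilde V_k),\gamma)=I(\widetilde V_k,\Psi^*\gamma)
\]
for all $\gamma\in H^3(M(l);\ZZ)$. By the second part of the lemma, $k\ZZ=l\ZZ$.
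\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
The symplectic class $\Omega=[\omega]+ce$ and the quadratic form $y\mapsto\int y^2\,\Omega^{n-2}$ on $H\otimes\RR$ do not depend on $k$. On $H^2(M;\RR)$ this form equals $\int_My^2\omega^{n-2}$. It has signature $(1,b_2(M)-1)$ there, by the Hodge index theorem and because $h^{2,0}(M)=0$. The class $e$ is orthogonal to $H^2(M;\RR)$ and has square $-c^{n-2}$. As $\Omega$ has positive square, the form is negative definite on the orthogonal complement of $\Omega$. So the group $\Gamma$ of automorphisms of $H$ which preserve $\Omega$ and the quadratic form is finite.

Every symplectomorphism between two of the $M(k)$ induces an element of $\Gamma$. Suppose that more than $|\Gamma|$ of them were symplectomorphic to a given one. Then two of these symplectomorphisms would induce the same element, and composing one with the inverse of the other would contradict Proposition \ref{prop:marked}. Thus the manifolds $M(k)$, $k\geq0$, fall into infinitely many symplectomorphism classes.
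\end{proof}

We do not know whether the conclusion of Theorem \ref{thm:blowup} can hold in dimension six, or for a toric manifold.

\end{document}
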